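\documentclass[11pt,a4paper]{article}
\usepackage[margin=28mm]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathrsfs,enumerate,esint,hyperref}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prp}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rmk}[thm]{Remark}
\newtheorem{exm}[thm]{Example}
\DeclareMathOperator{\dvg}{div}
\DeclareMathOperator{\id}{id}
\DeclareMathOperator{\supp}{supp}
\newcommand{\R}{\mathbb R}
\newcommand{\EE}{\mathbb E}
\newcommand{\GG}{\mathbb G}
\newcommand{\cH}{\mathcal H}
\newcommand{\cS}{\mathcal S}
\newcommand{\sT}{\mathscr T}
\newcommand{\sB}{\mathscr B}
\newcommand{\sX}{\mathscr X}
\newcommand{\sY}{\mathscr Y}
\newcommand{\sD}{\mathscr D}
\newcommand{\sK}{\mathscr K}
\newcommand{\fm}{\mathfrak m}
\newcommand{\sd}{\mathsf d}
\newcommand{\bo}{\mathbf o}
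\newcommand{\be}{\mathbf e}
\newcommand{\eps}{\varepsilon}
\newcommand{\tha}{\vartheta}
\newcommand{\mres}{\,\llcorner\,}

\begin{document}
\title{Multiphase anisotropic mean curvature flow without calibrations: weak-strong uniqueness and the sharp-interface limit}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove weak-strong uniqueness for multiphase anisotropic mean curvature flow in every dimension, with a separate surface tension and mobility for each pair of phases. We also show that the anisotropic Allen--Cahn system with the Garcke--Nestler--Stoth energy converges to this flow at an explicit rate, without an energy convergence hypothesis. Both results hold as long as a smooth solution with strictly minimizing tangent cones exists. Such a solution generally has no gradient flow calibration. We use instead a Lipschitz approximation theorem for partitions, a G{\aa}rding inequality, and an exact coarea formula for multiphase fields.
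\end{abstract}

\tableofcontents

\section{Introduction}

The energy and the mobility of a grain boundary depend on the two adjacent grains and on the orientation of the boundary. The basic model for the resulting motion is multiphase anisotropic mean curvature flow. Let $\Omega=\R^d/\mathbb Z^d$, $d\ge2$, be partitioned into phases $A_1,\dots,A_P$. Let $I_{ij}$ be the interface between $A_i$ and $A_j$, and let $\nu_{ij}$ be its normal pointing into $A_j$. Given surface tensions $\sigma_{ij}$ and mobilities $\mu_{ij}$, the normal velocity is prescribed by
\begin{equation}\label{flow}
V=-\mu_{ij}(\nu_{ij})H_{ij}\quad\text{on }I_{ij},\qquad H_{ij}=\dvg_{I_{ij}}D\sigma_{ij}(\nu_{ij}).
\end{equation}
Along a triple junction one imposes Herring's condition that
\begin{equation}\label{herring}
D\sigma_{ij}(\nu_{ij})+D\sigma_{jk}(\nu_{jk})+D\sigma_{ki}(\nu_{ki})\quad\text{is tangent to the junction.}
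\end{equation}
Formally, this is a gradient flow of $E=\sum_{i<j}\int_{I_{ij}}\sigma_{ij}(\nu_{ij})\,d\cH^{d-1}$.

In simulations the partition is replaced by a phase field $u$ with values in the Gibbs simplex $\GG=\{u\in[0,1]^P:\sum u_i=1\}$. Garcke, Nestler, and Stoth \cite{GNS98,GNS99} studied energies of the form
\begin{equation}\label{Eeps}
E_\eps[u]=\frac12\int_\Omega\Big(\eps\sum_{i<j}\sigma_{ij}(q_{ij})^2+\frac1\eps W(u)\Big)dx,\qquad q_{ij}=u_i\nabla u_j-u_j\nabla u_i,
\end{equation}
and related them to \eqref{flow}--\eqref{herring} by formal asymptotics and numerical experiments. We use the customary multi-obstacle potential
\begin{equation}\label{W}
W(u)=\frac{64}{\pi^2}\sum_{i<j}u_iu_j+\gamma\sum_{i<j<k}u_iu_ju_k,
\end{equation}
where $\gamma\ge\gamma_0(P)$ is fixed. By the \emph{anisotropic Allen--Cahn system} we mean the gradient flow of $E_\eps$, under the constraint $u\in\GG$, for the metric
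\begin{equation}\label{metric}
(v,w)_u=\eps\sum_{i<j}\int_\Omega g_{ij}(q_{ij})(u_iv_j-u_jv_i)(u_iw_j-u_jw_i)\,dx,\qquad g_{ij}=\frac{\sigma_{ij}+1}{\mu_{ij}+1}.
\end{equation}
This is the pairwise version of the metric in \cite{LSU}.

For two phases, Laux, Stinson, and Ullrich \cite{LSU} proved weak-strong uniqueness, as well as convergence of the anisotropic Allen--Cahn equation under an energy convergence hypothesis. They name the multiphase problem as the case of main physical interest. To our knowledge, all uniqueness and convergence results for weak solutions with junctions concern isotropic energies. Weak-strong uniqueness is due to Fischer, Hensel, Laux, and Simon \cite{FHLS} for planar networks and to Hensel and Laux \cite{HL} for double bubbles in $\R^3$, in both cases for the law $V=-H$. For isotropic Allen--Cahn systems, Laux and Simon \cite{LS} proved conditional convergence. Fischer and Marveggio \cite{FM} obtained the rate $\eps^{1/2}$ towards calibrated flows for a class of specially constructed potentials, extending the relative entropy method of \cite{FLS}. Recently Laux and Takasao \cite{LT} proved convergence to a Brakke flow for a weakly coupled system. Classical solutions of the anisotropic problem in the plane are constructed in \cite{KNP,BK}.

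The arguments in \cite{FHLS,HL,FM} rest on gradient flow calibrations. In our setting these would be $C^1$ vector fields $\mathbf c_i$ with $\mathbf c_i-\mathbf c_j=D\sigma_{ij}(\nu_{ij})$ and $\dvg(\mathbf c_i-\mathbf c_j)=H_{ij}$ on $I_{ij}$. At a triple junction their existence forces
\begin{equation}\label{obstr}
D\sigma_{ij}(\nu_{ij})+D\sigma_{jk}(\nu_{jk})+D\sigma_{ki}(\nu_{ki})=0,\qquad H_{ij}+H_{jk}+H_{ki}=0.
\end{equation}
Neither identity follows from \eqref{flow}--\eqref{herring}. The first fails in $d=3$ for arbitrarily weak anisotropies (Example \ref{twist}). The second says that the velocity of the junction is orthogonal to the cyclic sum of the vectors $\nu_{ij}/\mu_{ij}(\nu_{ij})$, which is false for general mobilities even in the plane.

We show that calibrations are not needed. It suffices that the tangent cones of the strong solution minimize the energy strictly. The following theorem summarizes Theorems \ref{existence}, \ref{wsu}, and \ref{sil} and Proposition \ref{criteria}.

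\begin{thm}
Let $d,P\ge2$, let the $\sigma_{ij}$ be smooth and uniformly convex, and let the $\mu_{ij}$ be positive and Lipschitz. Let $\bar\chi$ be a strong solution of \eqref{flow}--\eqref{herring} on $[0,T]$ whose tangent cones are strictly minimizing.
\begin{itemize}
\item Every distributional solution with initial datum $\bar\chi(0)$ coincides with $\bar\chi$.
\item The anisotropic Allen--Cahn system has dissipative solutions for all data of finite energy. For well-prepared data, every such solution $u_\eps$ satisfies
\[
\sup_{t\in[0,T]}\Big(\|u_\eps(t)-\bar\chi(t)\|_{L^1}+\big|E_\eps[u_\eps(t)]-E[\bar\chi(t)]\big|\Big)\le C\eps^{1/4}.
\]
\end{itemize}
The hypothesis on the cones is automatic if $d=2$ and all $\sigma_{ij}$ equal one norm, if $d=2$, $P=3$ and the strict triangle inequality holds, and for all $d$ and $P$ if the $\sigma_{ij}$ are $C^2$-close to the Euclidean norm.
\end{thm}

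The word ``strictly'' cannot be omitted (Remark \ref{split}). As in \cite{FHLS,FM}, the results stop at the first topological change. The strong solution is assumed to exist, to be smooth up to the junctions, and to have angles less than $\pi$ there. Junctions of any order are allowed, although beyond triple junctions smoothness is a real restriction. We do not claim that the exponent $1/4$ is optimal.

The main step is a second-order Taylor estimate on the space of all partitions: a surface integral that is stationary at a junction changes by at most a multiple of the quadratic tilt excess. In space this estimate compensates for the failure of the first identity in \eqref{obstr}, and in space-time for the failure of the second. It follows from a Lipschitz approximation theorem, which combines the maximal function method for a single interface \cite[Chapter 23]{Maggi} with an approximate form of Rockafellar's cyclical monotonicity \cite{Roc}. The idea of replacing pointwise coercivity by a G{\aa}rding inequality comes from quasiconvex problems for Sobolev maps, see Koumatos and Spirito \cite{KS} and Laux \cite{Laux}. The choice of cutoff layers with little excess also appears in \cite{Laux}.

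To treat phase fields, we round $u$ to a random partition whose expected energy is exactly the Modica--Mortola lower bound for \eqref{Eeps}. The rounding is a variant of the exponential clocks of Buchbinder, Naor, and Schwartz \cite{BNS}. Approximate coarea formulas based on random rounding occur in \cite{LLS}, and phase-field energies with prescribed anisotropic $\Gamma$-limit are constructed in \cite{Sti}.

Section \ref{s:prelim} introduces cones and the solution concepts for the sharp interface. In Section \ref{s:ac} we construct solutions of the Allen--Cahn system and prove the coarea formula. Section \ref{s:flat} studies partitions near a cone. Weak-strong uniqueness is proved in Section \ref{s:wsu} and the sharp-interface limit in Section \ref{s:sil}.

\subsection*{Notation}

We write $(\nabla X)_{kl}=\partial_lX_k$, and $D$ denotes the derivative in the normal variable $p$. A \emph{partition} of an $n$-dimensional domain is a map $\chi=(\chi_{A_1},\dots,\chi_{A_P})$ of locally bounded variation with values in the vertices $\be_1,\dots,\be_P$ of $\GG$. We set $I_{ij}=\partial^*A_i\cap\partial^*A_j$ and $I=\bigcup I_{ij}$, and we let $A_i^*$ be the union of $\partial^*A_i$ and the points of density one of $A_i$. Then $\cH^{n-1}$-almost every point lies in exactly one $I_{ij}$ with $i<j$ or has density one for exactly one phase \cite[Theorem 4.17]{AFP}.

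The symbol $\int_I$ abbreviates $\sum_{i<j}\int_{I_{ij}}d\cH^{n-1}$. Under this sign $\nu=\nu_{ij}$, $\sigma=\sigma_{ij}$, and so on. Hats refer to a cone and bars to the strong solution. The constants $c,C>0$ may depend on the anisotropies, on $\gamma$, and on the cone or strong solution under consideration.

\section{Anisotropies, cones, and multiphase mean curvature flow}\label{s:prelim}

This section fixes the assumptions and the two notions of solution for \eqref{flow}--\eqref{herring}.

\subsection{Admissible anisotropies}

For $i\ne j$ the functions $\sigma_{ij},\mu_{ij}:\R^d\to\R$ are positively $1$-homogeneous and positive away from the origin, with $\sigma_{ji}(p)=\sigma_{ij}(-p)$ and $\mu_{ji}(p)=\mu_{ij}(-p)$. We assume that $\mu_{ij}$ is Lipschitz, that $\sigma_{ij}\in C^\infty(\R^d\setminus\{0\})$, and that $\sigma_{ij}^2$ is strongly convex. Then, by \cite[Lemma 2.4]{LSU},
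\begin{equation}\label{dziuk}
c|p-p'|^2\le\sigma_{ij}(p)-D\sigma_{ij}(p')\cdot p\le C|p-p'|^2\qquad\text{for }|p|=|p'|=1.
\end{equation}

An \emph{integrand} is a family of Borel functions $F_{ij}(x,p)$, $i<j$, that are positively $1$-homogeneous in $p$. We put $F[\chi]=\int_IF(x,\nu)$. Its first variation along a vector field $X$ is
\begin{equation}\label{firstvar}
\delta F(\chi)[X]=\int_I\Big(\nabla_xF\cdot X+DF\cdot\big((\dvg X)\nu-(\nabla X)^T\nu\big)\Big).
\end{equation}
We call $F$ \emph{critical} at $\chi$ if this vanishes for all compactly supported $X$. In particular $E[\chi]=\sigma[\chi]$ and
\[
\delta E(\chi)[X]=\int_IT(\nu):\nabla X,\qquad T_{ij}(p)=\sigma_{ij}(p)\,\mathrm{Id}-p\otimes D\sigma_{ij}(p).
\]

\subsection{Strictly minimizing cones}

Let $\emptyset\ne J\subset\{1,\dots,P\}$, and let $(a_i)_{i\in J}$ be affinely independent vectors. The associated \emph{simplicial cone} $\hat\chi$ has the phases
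\[
\hat A_i=\{x:a_i\cdot x>a_j\cdot x\text{ for all }j\in J\setminus\{i\}\},\qquad i\in J,
\]
and the normals $\hat\nu_{ij}=(a_j-a_i)/|a_j-a_i|$. For $|J|=2$ it is a hyperplane, and for $|J|=3$ it is a triple junction with arbitrary angles less than $\pi$. The \emph{tilt} of a partition $\chi$ is defined on $I_{ij}$ by
\[
\hat\tau=|\nu-\hat\nu_{ij}|\quad\text{if }i,j\in J,\qquad\hat\tau=1\quad\text{otherwise.}
\]

\begin{dfn}\label{strict}
The cone $\hat\chi$ is \emph{strictly minimizing} if there is $c>0$ such that every partition $\chi$ that agrees with $\hat\chi$ outside a compact subset of a ball $U$ satisfies
\[
\int_{I\cap U}\sigma(\nu)-\int_{\hat I\cap U}\sigma(\hat\nu)\ge c\int_I\hat\tau^2 .
\]
\end{dfn}

This is the analogue for junctions of strong quasiconvexity. The following criteria are proved in Subsection \ref{s:criteria}. The first is a strict paired calibration in the sense of Lawlor and Morgan \cite{LM}.

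\begin{prp}\label{criteria}
A simplicial cone that satisfies \eqref{herring} is strictly minimizing in each of the following cases.
\begin{enumerate}[(i)]
\item There are vectors $\mathbf c_1,\dots,\mathbf c_P$ with $\mathbf c_i-\mathbf c_j=D\sigma_{ij}(\hat\nu_{ij})$ for distinct $i,j\in J$, and with $(\mathbf c_i-\mathbf c_j)\cdot p<\sigma_{ij}(p)$ for all other pairs $i\neq j$ and all $p\ne0$.
\item $d=2$, and either all $\sigma_{ij}$ equal the same even function, or $P=3$ and $\sigma_{ij}<\sigma_{ik}+\sigma_{kj}$ on $S^1$ for distinct $i,j,k$.
\item $\|\sigma_{ij}-1\|_{C^2(S^{d-1})}\le\delta_0(d,P)$ for all $i\ne j$.
\end{enumerate}
\end{prp}

\begin{exm}\label{twist}
Let $d=3$, and let all $\sigma_{ij}$ equal the even function
\[
\sigma(p)=|p|+\delta\,p_3\operatorname{Re}(p_1+\mathrm ip_2)^3/|p|^3
\]
with $\delta\ne0$ small. Take as $\hat\nu_{12},\hat\nu_{23},\hat\nu_{31}$ the cube roots of unity in the plane $\{p_3=0\}$. For each of them $D\sigma(\hat\nu)=\hat\nu+(0,0,\delta)$. Hence \eqref{herring} holds and the cone is strictly minimizing, but the first sum in \eqref{obstr} is $(0,0,3\delta)$. For mobilities $\mu_{ij}=|\cdot|$, the cylinder over any smooth planar network flow is a solution for this $\sigma$.
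\end{exm}

\subsection{Strong and distributional solutions}

\begin{dfn}\label{strong}
Let $f^0\in C^\infty(\Omega;\R^P)$, and let $(\Phi_t)_{t\in[0,T]}$ be a smooth family of diffeomorphisms of $\Omega$ with $\Phi_0=\id$. Put $f(\cdot,t)=f^0\circ\Phi_t^{-1}$, and let $J(x,t)$ be the set of indices that maximize $f_i(x,t)$. Assume that the vectors $\nabla f_i(x,t)$, $i\in J(x,t)$, are affinely independent at every point. The partition $\bar\chi(t)$ with phases $\bar A_i(t)=\{x:J(x,t)=\{i\}\}$ is a \emph{strong solution} if \eqref{flow} and \eqref{herring} hold. Its \emph{tangent cone} at $(x,t)$ is the simplicial cone of these vectors.
\end{dfn}

Every smooth cluster with only triple junctions and with angles less than $\pi$ can be written in this way. Indeed, near a junction suitable positive multiples of defining functions of the three sheets add up to zero, and local choices of $f^0$ can be joined by a partition of unity. Integrating by parts on each interface, where the boundary terms cancel by \eqref{herring}, we get
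\begin{equation}\label{strongvar}
\delta E(\bar\chi(t))[X]=\int_{\bar I(t)}H\,X\cdot\bar\nu .
\end{equation}

For a partition of space-time we denote the interfaces by $\mathbf I_{ij}$ and the normal by $N=(N_x,N_t)$. The slices satisfy $\nu=N_x/|N_x|$ and $d\cH^{d-1}dt=|N_x|\,d\cH^d$. The next definition is the multiphase form of the one in \cite{LSU}.

\begin{dfn}
A \emph{distributional solution} is a partition $\chi$ of $\Omega\times(0,T)$ of finite perimeter, with $\chi\in C([0,T];L^1(\Omega))$ and $\chi(t)\in BV(\Omega)$ for all $t$, such that
\begin{enumerate}[(i)]
\item $N_t=-V|N_x|$ on $\mathbf I$ for a function $V$ with $\int_0^T\int_{I(t)}V^2\,dt<\infty$;
\item $-\int_0^T\int_{I(t)}\mu(\nu)^{-1}VX\cdot\nu\,dt=\int_0^T\delta E(\chi(t))[X]\,dt$ for all $X\in C^1(\Omega\times[0,T])^d$;
\item $E[\chi(T')]+\int_0^{T'}\int_{I(t)}\mu(\nu)^{-1}V^2\,dt\le E[\chi(0)]$ for all $T'\in[0,T]$.
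\end{enumerate}
\end{dfn}

\begin{rmk}\label{split}
Let $\sigma_{12}=2|\cdot|$ and $\sigma_{13}=\sigma_{23}=|\cdot|$, and let the mobilities be isotropic with $\mu_{13}>\mu_{23}$. A flat interface between phases $1$ and $2$ is minimizing, but not strictly. A ball of phase $1$ inside phase $2$ can shrink as a strong solution. It can also open a shell of phase $3$ whose inner sphere moves faster than the outer one. This is a second distributional solution with the same initial datum.
\end{rmk}

\section{The anisotropic Allen--Cahn system}\label{s:ac}

In this section we define and construct solutions of the phase-field model, and we express $E_\eps$ through sharp interfaces.

For vectors with vanishing sum we have $v_j=\sum_i(u_iv_j-u_jv_i)$. Hence $\|v\|_u^2$ is comparable to $\eps\|v\|_{L^2}^2$, and the integrand of $E_\eps$ is strongly convex in $\nabla u$. The derivative of $s\mapsto E_\eps[u\circ(\id+sX)^{-1}]$ at $s=0$ is
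\begin{equation}\label{innervar}
\delta E_\eps(u)[X]=\int_\Omega\frac12\Big(\eps\sum_{i<j}\sigma_{ij}(q_{ij})^2+\frac{W(u)}\eps\Big)\dvg X\,dx-\eps\sum_{i<j}\int_\Omega\sigma_{ij}(q_{ij})\,q_{ij}\cdot\nabla X\,D\sigma_{ij}(q_{ij})\,dx .
\end{equation}
A regular solution of the gradient flow satisfies $\frac d{dt}E_\eps=-\|\partial_tu\|_u^2$ and $\delta E_\eps(u)[X]=(\partial_tu,X\cdot\nabla u)_u$. With $v=\partial_tu+X\cdot\nabla u$ these combine to
\[
\frac d{dt}E_\eps[u]+\|v\|_u^2=\delta E_\eps(u)[X]+(v,X\cdot\nabla u)_u .
\]
We keep only a weakened form of this identity and allow for an energy defect. The constants $c_*,C_*>0$ below depend only on $d$, $P$, and the anisotropies. They are fixed in the proof of Theorem \ref{existence}.

\begin{dfn}\label{diss}
A map $u\in H^1(\Omega\times(0,T);\GG)$ is a \emph{dissipative solution} if there is a nonincreasing function $e$ on $[0,T]$ with $e(0)=E_\eps[u(0)]<\infty$ and $e(t)\ge E_\eps[u(t)]$, such that
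\begin{multline}\label{dissineq}
\big[\zeta e\big]_0^{T'}-\int_0^{T'}\zeta'e\,dt+c_*\eps\int_0^{T'}\zeta\|v\|_{L^2}^2\,dt\\
\le\int_0^{T'}\zeta\Big(\delta E_\eps(u)[X]+(v,X\cdot\nabla u)_u+C_*\big(\|\nabla X\|_\infty+\|X\|_\infty^2\big)\big(e-E_\eps[u]\big)\Big)dt
\end{multline}
for all $T'\le T$, all Lipschitz $\zeta\ge0$, and all $X\in C([0,T];C^1(\Omega)^d)$, where $v=\partial_tu+X\cdot\nabla u$.
\end{dfn}

\subsection{Existence of dissipative solutions}

\begin{thm}\label{existence}
For every $u^0\in H^1(\Omega;\GG)$ and $\eps>0$, the minimizing movements scheme
\[
u^k\in\operatorname*{arg\,min}_{u\in H^1(\Omega;\GG)}\Big\{E_\eps[u]+\frac1{2h}\|u-u^{k-1}\|^2_{u^{k-1}}\Big\}
\]
converges along a sequence $h\to0$ to a dissipative solution with $u(0)=u^0$.
\end{thm}

\begin{proof}
Minimizers exist by the direct method. For $t=(k-1)h+s$ with $0<s\le h$, put $\underline u(t)=u^{k-1}$, and let $\tilde u(t)$ be a minimizer with $h$ replaced by $s$. Set $w=(\tilde u-\underline u)/s$, and let $u_h$ be the piecewise affine interpolation. Define $e_h$ by $e_h(0)=E_\eps[u^0]$ and
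\[
e_h'=-\tfrac12\|\partial_tu_h\|^2_{\underline u}-\tfrac12\|w\|^2_{\underline u}.
\]
De Giorgi's identity \cite[Theorem 3.1.4]{AGS}, applied in each step, says that $e_h(kh)=E_\eps[u^k]$. Inner variations of $\tilde u$ preserve the constraint and give $\delta E_\eps(\tilde u)[X]=(w,X\cdot\nabla\tilde u)_{\underline u}$. Completing squares, with $v_h=\partial_tu_h+X\cdot\nabla\tilde u$,
\begin{equation}\label{discrete}
e_h'+\tfrac12\|v_h\|_{\underline u}^2\le\delta E_\eps(\tilde u)[X]+(v_h,X\cdot\nabla\tilde u)_{\underline u}.
\end{equation}

Along a subsequence, $e_h\to e$ pointwise by Helly's theorem. The three interpolations converge to the same $u$ in $L^2(\Omega)$, uniformly in time, and their gradients converge weakly. Also $v_h\rightharpoonup v$ in $L^2$. Lower semicontinuity gives $e(t)\ge E_\eps[u(t)]$.

We have $E_\eps[\tilde u]\le E_\eps[\underline u]\to e$ for almost every $t$. Expand the energy density in the gradient variable around $\nabla u$, keeping its first argument equal to $\tilde u$ or $\underline u$. The terms of order zero and one converge by dominated and weak convergence. Strong convexity therefore yields
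\begin{equation}\label{defect}
\limsup_{h\to0}\ \eps\int_0^{T'}\zeta\big(\|\nabla\tilde u-\nabla u\|_{L^2}^2+\|\nabla\underline u-\nabla u\|_{L^2}^2\big)dt\le C\int_0^{T'}\zeta\,(e-E_\eps[u])\,dt .
\end{equation}
The integrand of \eqref{innervar} is $C^{1,1}$ in the gradient variable. By the same expansion, replacing $\delta E_\eps(\tilde u)[X]$ with $\delta E_\eps(u)[X]$ in the limit costs at most $C\|\nabla X\|_\infty$ times the right-hand side of \eqref{defect}.

Finally, $g_{ij}$ is bounded and $p\mapsto g_{ij}(p)p$ is Lipschitz. So the last term of \eqref{discrete} differs from $(v_h,X\cdot\nabla u)_u$ by at most
\[
C\eps\|X\|_\infty\int_\Omega|v_h|\big(|\nabla\tilde u-\nabla u|+|\nabla\underline u-\nabla u|+|\underline u-u||\nabla u|\big)dx .
\]
We apply Young's inequality, absorb $\frac14\|v_h\|^2_{\underline u}$, and pass to the limit using \eqref{defect}. This gives \eqref{dissineq}.
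\end{proof}

\subsection{A multiphase coarea formula}

Let $Z_1,\dots,Z_P$ be independent random variables with density $\mathsf p(z)=2\pi^{-1/2}z^{1/2}\mathrm e^{-z}$ on $(0,\infty)$. Given a map $u$ with values in $\GG$, let $\chi^Z(x)=\be_i$ if $i$ maximizes $u_i(x)/Z_i$. Put
\[
\rho_{ij}(u)=\int_0^\infty s\,\mathsf p(su_i)\,\mathsf p(su_j)\prod_{k\ne i,j}\mathbb P(Z_k>su_k)\,ds .
\]

\begin{lem}\label{coarea}
\begin{enumerate}[(i)]
\item If $u\in H^1_{\rm loc}$ on a domain of any dimension, then $\chi^Z$ is almost surely a partition. For every nonnegative integrand, and hence for every integrable one,
\[
\EE F[\chi^Z]=\sum_{i<j}\int\rho_{ij}(u)F_{ij}(x,q_{ij})\,dx .
\]
\item There is $\gamma_0(P)$ such that $\sum_{i<j}\rho_{ij}^2\le W$ on $\GG$ whenever $\gamma\ge\gamma_0$.
\item $\EE|\chi^Z-u|\le CW(u)$.
\end{enumerate}
\end{lem}

\begin{proof}
(i) Use the precise representative of $u$. A Lebesgue point at which the maximizing index is unique has density one for that phase. Fix $i<j$ and $c>0$, and condition on $(Z_k)_{k\ne j}$. Within $\{u_i>c\}$, the indices $i$ and $j$ tie on the level set $\{\psi=Z_j\}$ of the Sobolev function $\psi=Z_iu_j/\max\{u_i,c\}$, and there $\nabla\psi=Z_iq_{ij}/u_i^2$.

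For almost every level, the level set agrees up to a null set with the reduced boundary of the sublevel set, its normal is $\nabla\psi/|\nabla\psi|$, and the coarea formula holds \cite{MSZ}. Thus the expected integral of $F_{ij}$ over the part of this level set on which $i$ and $j$ are maximizing equals
\[
\int_{\{u_i>c\}}\EE\Big[\mathsf p\Big(\frac{Z_iu_j}{u_i}\Big)\frac{Z_i}{u_i^2}\prod_{k\ne i,j}1_{\{Z_k\ge Z_iu_k/u_i\}}\Big]F_{ij}(x,q_{ij})\,dx .
\]
The substitution $Z_i=su_i$ turns the expectation into $\rho_{ij}(u)$. Strict inequalities give the same value, so triple ties are negligible. Now let $c\to0$. The choice $F_{ij}=|p|$ and Federer's criterion show that the perimeters are locally finite.

(ii) Bounding the probabilities by $1$ gives $\rho_{ij}\le\frac8\pi\sqrt{u_iu_j}\,(u_i+u_j)^{-3}$. Bounding them by $C\mathrm e^{-su_k/2}$ gives $\rho_{ij}\le C\sqrt{u_iu_j}$. Use the first bound if $u_i+u_j\ge\frac12$ and the second otherwise. This yields $\rho_{ij}^2\le\frac{64}{\pi^2}u_iu_j+Cu_iu_j\sum_{k\ne i,j}u_k$.

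(iii) If $u_i\ge\frac12$, then $\mathbb P(\chi^Z\ne\be_i)\le\sum_{k\ne i}\mathbb P(Z_k\le2u_kZ_i)\le C(1-u_i)\le CW(u)$, and also $|u-\be_i|\le CW(u)$. If all $u_i\le\frac12$, then $W(u)\ge c$.
\end{proof}

With $\lambda_{ij}=\eps\sigma_{ij}(q_{ij})-\rho_{ij}(u)$ we obtain the identity
\begin{equation}\label{MM}
E_\eps[u]=\EE E[\chi^Z]+\int_\Omega\mathfrak d\,dx,\qquad\mathfrak d=\frac1{2\eps}\Big(\sum_{i<j}\lambda_{ij}^2+W-\sum_{i<j}\rho_{ij}^2\Big).
\end{equation}
By (ii) and Young's inequality,
\begin{equation}\label{equi}
\eps^{-1}\lambda_{ij}^2\le2\mathfrak d,\qquad\eps|q_{ij}|^2\le C\big(\rho_{ij}|q_{ij}|+\mathfrak d\big).
\end{equation}

\section{Partitions close to a cone}\label{s:flat}

The goal of this section is the Taylor estimate of Lemma \ref{taylor}. We fix a simplicial cone $\hat\chi$ in $\R^n$, $n\ge2$. Later $n$ will be $d$ or $d+1$. We write $\cH=\cH^{n-1}$ and $f_i(x)=a_i\cdot x$, and we set $Y=\operatorname{span}\{a_i-a_j:i,j\in J\}$. Let
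\[
\hat\tha_i=\min\{1,\max_{j\in J}f_j-f_i\}\quad\text{for }i\in J,\qquad\hat\tha_i=1\quad\text{otherwise}.
\]
To a partition $\chi$ of $\R^n$ we associate the measures
\[
\hat\sT=\hat\tau^2\,\cH\mres I,\qquad\hat\sB=\sum_i\chi_{A_i}\hat\tha_i\,dx,\qquad\hat\sX=\hat\sT+\hat\sB .
\]
The symbol $K_+$ stands for a neighborhood of $K$ whose width depends only on the cone and may grow from one use to the next. A measure $\varsigma$ is \emph{regular} if $\varsigma(B_s(x))\le s^{n-1}$ for all $x$ and all $s\le1$. Up to constants, Lebesgue measure and the surface measure of a bi-Lipschitz image of $\hat I$ are regular.

\subsection{Lipschitz approximation}

For a map $w:\R^n\to Y$ with small Lipschitz constant, let $\chi^w=\hat\chi\circ(\id+w)$, with phases $A_i^w$, interfaces $I^w_{ij}$, and normal $\nu^w$. We fix $\delta_1>0$ sufficiently small in terms of the cone.

\begin{thm}\label{lip}
For every partition $\chi$ of $\R^n$ there are a map $w:\R^n\to Y$ with $|w|+|\nabla w|\le\delta_1$, a Borel function $\omega\ge0$, and a Borel set $\cS$ with the following properties.
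\begin{enumerate}[(i)]
\item $|w|\le\omega$, and on every Lipschitz hypersurface the tangential gradient of $w$ is bounded by $\omega$ almost everywhere.
\item If $x\in A_i^*\setminus\cS$, then $i\in J$ and $x+w(x)$ lies in the closure of $\hat A_i$.
\item $\int_K(\omega^2+1_\cS)\,d\varsigma\le C\hat\sX(K_+)$ for all Borel sets $K$ and all regular $\varsigma$.
\item $\sum_{i<j}|\nu\,\cH\mres I_{ij}-\nu^w\cH\mres I_{ij}^w|(K)\le C\hat\sX(K_+)$ for all Borel sets $K$.
\end{enumerate}
\end{thm}

\begin{proof}
Let $\fm=\hat\tau\,\cH\mres I$. In Steps 1--6 we construct $w$ on a closed unit ball $B^\circ$ with center $x_0$.

\emph{Step 1: Upper density bounds.} For $i\in J$ the vectors $\hat\nu_{ij}$, $j\in J\setminus\{i\}$, are linearly independent. So there are unit vectors $\bo_i$ and $c_0\in(0,\frac12)$ with $\bo_i\cdot\hat\nu_{ij}\ge2c_0$. On $\partial^*A_i\cap\{\hat\tau\le c_0\}$ the outer normal satisfies $\bo_i\cdot\nu\ge c_0$. The divergence theorem on $A_i$, applied to a cutoff times $\bo_i$, gives for concentric balls
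\begin{equation}\label{upper}
\cH(I\cap B_s)\le Cs^{n-1}+C\fm(B_{2s}\cap\{\hat\tau>c_0\}).
\end{equation}
Consequently, for $0<\lambda\le c_0$,
\begin{equation}\label{upper2}
\fm(B_s)\le C\lambda s^{n-1}+C\fm(B_{2s}\cap\{\hat\tau>\lambda\}).
\end{equation}

We will choose $\delta$ small and then $\beta_0$ small. Put $\beta^2=\hat\sX(B_{100}(x_0))$. If $\beta>\beta_0$, take $w=0$, $\omega=0$, and $\cS=B^\circ$. Then \eqref{bad} below follows from \eqref{upper}. So assume $\beta\le\beta_0$. By \eqref{upper} and the Cauchy--Schwarz inequality, and because $\{0<\hat\tha_i<t\}$ has measure at most $Ct$ in $B_{50}(x_0)$ for $t<1$,
\begin{equation}\label{small}
\fm(B_{50}(x_0))+\|\chi-\hat\chi\|_{L^1(B_{50}(x_0))}\le C\beta .
\end{equation}

\emph{Step 2: The exceptional set.} On $B^\circ$ define
\[
M(x)=\sup_{0<s\le30}s^{1-n}\fm(B_s(x)),\qquad\cS=\{M>\delta\},\qquad\omega_0=\min\{M,\delta\}+\beta .
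\]
Let $\lambda\le\delta$. By \eqref{upper2}, each point of $\{M>\lambda\}$ is the center of a ball with $\lambda s^{n-1}\le C\fm(B_{2s}\cap\{\hat\tau>\lambda/C\})$. For regular $\varsigma$, Vitali's lemma yields
\[
\varsigma(\{M>\lambda\})\le C\lambda^{-1}\fm(B_{61}(x_0)\cap\{\hat\tau>\lambda/C\}).
\]
We use this for $\lambda=\delta$, and we also integrate it against $\lambda\,d\lambda$. This bounds the first two terms in
\begin{equation}\label{bad}
\int_{B^\circ}\omega_0^2\,d\varsigma+\varsigma(\cS)+\cH(I\cap\cS)\le C_\delta\beta^2 .
\end{equation}
For the third term, choose for $x\in\cS$ a radius $s$ with $\fm(B_s(x))>\delta s^{n-1}$ that exceeds half the supremum of all such radii. By \eqref{small} we have $s\le1$. Hence $\fm(B_{20s}(x))\le Cs^{n-1}$, and \eqref{upper} gives $\cH(I\cap B_{10s}(x))\le Cs^{n-1}$. Now apply Vitali's lemma to the balls $B_{2s}(x)$ as before.

In Steps 3--6 the constants do not depend on $\delta$ or $\beta_0$.

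\emph{Step 3: Lower density bounds.} Let $G_i=(B^\circ\cap A_i^*)\setminus\cS$. We claim that
\begin{equation}\label{lower}
|A_i\cap B_s(x)|\ge c_1s^n\qquad\text{for }x\in G_i,\ s\le2 .
\end{equation}
We have $\partial_y\chi_{A_i}\ge-|y|\,\fm$ for all $y\in\hat A_i$ if $i\in J$, and for all $y\in\R^n$ if $i\notin J$. Choose $y_0$ with $|y_0|\ge2$ such that $B_2(y_0)$ consists of such vectors, and put $R=|y_0|+1$. Integrating along the segments from $B_s(x)$ to $B_s(x+sy_0)$, we find for $Rs\le2$
\[
|A_i\cap B_s(x)|\,|B_s(x+sy_0)\setminus A_i|\le Cs^{n+1}\fm(B_{Rs}(x))\le C\delta s^{2n}.
\]
Let $c_1=\frac12R^{-n}|B_1|$, and let $\delta$ be small. If \eqref{lower} holds for $s$, then $A_i$ fills half of $B_s(x+sy_0)$, so \eqref{lower} holds for $Rs$. It holds for all small $s$ because $x\in A_i^*$. This proves the claim. By \eqref{small}, it follows that $G_i=\emptyset$ for $i\notin J$.

\emph{Step 4: An almost convex potential.} Let $\mathbf a=\sum_{i\in J}\chi_{A_i}a_i$. On $I_{ij}$ with $i,j\in J$, the derivative of $\mathbf a$ has density $(a_j-a_i)\otimes\nu$, and $(a_j-a_i)\otimes\hat\nu_{ij}$ is symmetric and positive semidefinite. So $\nabla\mathbf a$ is symmetric and positive semidefinite up to an error bounded by $C\fm$.

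On a ball $U$ of radius $2s\le4$ that meets $B^\circ$, define the continuous function
\[
\varphi(y)=\fint_U\int_0^1\mathbf a(z+\theta(y-z))\cdot(y-z)\,d\theta\,dz .
\]
For smooth $\mathbf a$, differentiation gives
\[
(\nabla\varphi-\mathbf a)(y)=\fint_U\int_0^1\theta\,(\nabla\mathbf a^T-\nabla\mathbf a)(z+\theta(y-z))(y-z)\,d\theta\,dz .
\]
As in \cite[Lemma 7.16]{GT}, a change of variables and mollification lead to
\begin{equation}\label{curl}
|\nabla\varphi-\mathbf a|\le C\mathcal I\quad\text{in }U,\qquad\mathcal I(y)=\int_{\overline U}|y-z|^{1-n}\,d\fm(z).
\end{equation}
Again for smooth $\mathbf a$, with $z_\theta=x+\theta(y-x)$,
\[
\varphi(x)-\varphi(y)-\mathbf a(y)\cdot(x-y)=\int_0^1\Big((\nabla\varphi-\mathbf a)(z_\theta)\cdot(x-y)+\theta\,(y-x)\cdot\nabla\mathbf a(z_\theta)(y-x)\Big)d\theta .
\]
Average the negative part over $y$ in a ball $U'\subset U$ that contains $x$. The first term contributes at most $C\int_{U'}|z-x|^{1-n}\mathcal I(z)\,dz$. The second contributes at most $C\int_{\overline{U'}}|z-x|^{2-n}d\fm(z)$, which obeys the same bound by Fubini's theorem. The estimate survives mollification at every $x$ with $\sup_{t<1}t^{1-n}\fm(B_t(x))<\infty$, in particular at almost every $x$.

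Put $v_j=\varphi-f_j$. For $y\in A_j$ the left-hand side above equals $v_j(x)-v_j(y)$. Therefore, for such $x$ and every set $Q\subset A_j\cap U'$ with $|Q|\ge c|U'|$,
\begin{equation}\label{sub}
\fint_Qv_j\le v_j(x)+C\int_{U'}|z-x|^{1-n}\mathcal I(z)\,dz .
\end{equation}
Composing the two Riesz kernels, we have for $x\in U$
\[
\int_U|z-x|^{1-n}\mathcal I(z)\,dz\le C\Pi_s(x),\qquad\Pi_s(x):=\int_0^{8s}t^{1-n}\fm(B_t(x))\,dt .
\]

Now let $x\in G_i$ and $B_s(x)\subset U$. Apply \eqref{sub} with $U'=B_t(x)$ and $Q=A_i\cap B_{t/2}(x)$, and average over the points of $A_i\cap B_t(x)$. By \eqref{lower},
\[
\fint_{A_i\cap B_{t/2}(x)}v_i\le\fint_{A_i\cap B_t(x)}v_i+Ct^{1-n}\int_{B_t(x)}\mathcal I .
\]
Summing over $t=2^{-k}s$, $k\ge0$, gives
\begin{equation}\label{super}
v_i(x)\le\fint_{A_i\cap B_s(x)}v_i+C\Pi_s(x).
\end{equation}

\emph{Step 5: Approximate cyclical monotonicity.} Let $\sd(x,y)$ be the infimum of the integral of $\omega_0$ over Lipschitz curves from $x$ to $y$ in $B^\circ$, and let $\bar\sd(y)=\fint_{B^\circ}\sd(y,\cdot)$. If $x\in B^\circ\setminus\cS$ and $z\in B^\circ$ with $|z-x|=t\le1$, then $\omega_0(z)\ge(17t)^{1-n}\fm(B_{16t}(x))$. Indeed, this number is at most $M(z)$ and at most $\delta$. Integrating in $t$, we get
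\begin{equation}\label{Pi}
\Pi_s(x)\le C\sd(x,y)\qquad\text{for }x\in B^\circ\setminus\cS,\ s\le2,\ |x-y|\ge s/2 .
\end{equation}

Let $x_k\in G_{i_k}$, where $k$ runs through a cycle of length at most $P$. We claim that for every $y\in B^\circ$
\begin{equation}\label{cyc}
\sum_k(f_{i_k}-f_{i_{k+1}})(x_k)\ge-C\sum_k\sd(x_k,y).
\end{equation}
Let $s$ be the diameter of $\{x_k\}$. If $s=0$, the left-hand side vanishes. Otherwise take $U=B_{2s}(x_1)$. The left-hand side equals $\sum_k(v_{i_k}(x_{k-1})-v_{i_k}(x_k))$. By \eqref{super} and by \eqref{sub} with $U'=U$, this is at least $-C\sum_k\Pi_s(x_k)$. Each $x_k$ has distance at least $s/2$ from some $x_l$. So \eqref{cyc} follows from \eqref{Pi} and the triangle inequality.

We also need the estimate
\begin{equation}\label{anchor}
(f_i-f_j)(x)\ge-C\bar\sd(x)\qquad\text{for }x\in G_i,\ j\in J .
\end{equation}
It suffices to consider an index $j$ that maximizes $f_j(x)$. Take $s=1$, $U=B_2(x)$, and $Q=A_j\cap\hat A_j\cap U$. Then $|Q|\ge c$ by \eqref{small}, so that \eqref{sub} and \eqref{super} give
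\[
(f_j-f_i)(x)=v_i(x)-v_j(x)\le\fint_{A_i\cap B_1(x)}v_i-\fint_Qv_j+C\Pi_1(x).
\]
Let $\hat\varphi=\max_{k\in J}f_k$. By \eqref{small}, \eqref{curl}, and Poincar\'e's inequality, $\varphi-\hat\varphi$ is within $C\beta$ of a constant in $L^1(U)$. On $Q$ we have $v_j=\varphi-\hat\varphi$. Moreover $v_i=\varphi-\hat\varphi+(\hat\varphi-f_i)$. The last bracket vanishes on $\hat A_i$, and it is bounded on $U$ because $\hat A_i$ meets $B_1(x)$ by \eqref{small} and \eqref{lower}. Hence the two averages differ by at most $C\beta$. Finally, $\beta+\Pi_1(x)\le C\bar\sd(x)$ by \eqref{Pi}. This proves \eqref{anchor}.

\emph{Step 6: Construction of $w$.} For a large constant $L$ and $i,j\in J$, define
\[
b_{ij}(y)=\inf_{x\in G_i}\big\{(f_i-f_j)(x)+L\,\sd(x,y)\big\},
\]
with $\inf\emptyset=\infty$. The finite ones among these functions are $L$-Lipschitz for $\sd$. By \eqref{cyc}, the sum of the $b_{ij}(y)$ along any cycle of distinct indices is nonnegative. By \eqref{anchor}, $b_{ij}\ge-C\bar\sd$.

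Let $\psi_j(y)$ be the minimum of $\sum_kb_{i_ki_{k+1}}(y)$ over all paths of distinct indices that end in $j$, including the trivial path with value $0$. Then $\psi_j$ is $PL$-Lipschitz for $\sd$, and $|\psi_j|\le C\bar\sd$. Since there are no negative cycles, $\psi_j\le\psi_i+b_{ij}$. On $G_i$ this gives $f_j+\psi_j\le f_i+\psi_i$. Define $w(y)\in Y$ by
\[
(a_i-a_j)\cdot w=\psi_i-\psi_j\qquad\text{for all }i,j\in J .
\]
Then (ii) holds in $B^\circ$, and $|w|+|\nabla w|\le C(\delta+\beta)$. Along any Lipschitz curve, the derivative of $w$ with respect to arc length is at most $C\omega_0$ almost everywhere. So (i) holds with $\omega=C(\omega_0+\bar\sd)$.

Using straight segments, we have $\bar\sd\le Ck*(1_{B^\circ}\omega_0)$ with $k=|\cdot|^{1-n}1_{B_2}\in L^1$. If $\varsigma$ is regular, then so is $k*\varsigma$, up to a constant. Thus Jensen's inequality and \eqref{bad} give $\int_{B^\circ}\omega^2d\varsigma\le C_\delta\beta^2$.

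\emph{Step 7: Patching.} Cover $\R^n$ by unit balls with bounded overlap, and join the local maps $w$ by a partition of unity with bounded gradients. Let $\cS$ be the union of the local exceptional sets, and let $\omega$ be a large multiple of the sum of the local functions. Property (ii) is preserved because $\hat A_i$ is convex. Properties (i) and (iii) follow by summation, and so does $\cH(I\cap\cS\cap K)\le C\hat\sX(K_+)$. We now fix $\delta$ and $\beta_0$ so small that $|w|+|\nabla w|\le\delta_1$.

By (ii), almost every point of $I_{ij}\setminus\cS$ lies in $I^w_{ij}$, so $\nu=\pm\nu^w$ there. The sign is positive. Indeed, $\nu^w$ is close to $\hat\nu_{ij}$, and $\hat\tau\le C\delta$ at Lebesgue points outside $\cS$.

It remains to bound the part of $\partial^*A_i^w$ that is not contained in $\partial^*A_i\setminus\cS$. On it we have $\bo_i\cdot\nu^w\ge c_0$. Test $\nabla(\chi_{A_i}-\chi_{A_i^w})$ with $\bo_i$ times a cutoff for $K$. The common part of the two boundaries cancels, and $\chi=\chi^w$ almost everywhere outside $\cS$. So the measure of that part in $K$ is at most
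\[
C\cH(I\cap\cS\cap K_+)+C|\cS\cap K_+|\le C\hat\sX(K_+).
\]
This proves (iv).
\end{proof}

We write $(\id+w)^{-1}=\id+\check w$ and denote the tangential gradient by $\nabla'$. By (i) and (iii), applied on $I^w$,
\begin{equation}\label{H1}
\int_{\hat I\cap K}\big(|\check w|^2+|\nabla'\check w|^2\big)\le C\hat\sX(K_+).
\end{equation}

\subsection{A Taylor estimate and a gluing lemma}

For an integrand $F$, let $\|F\|$ be the sum of two quantities. The first is the supremum of $|F_{ij}(x,p)|$ over all pairs and all $|p|=1$. The second is the supremum, over $i,j\in J$ and $|p-\hat\nu_{ij}|\le\frac12$, of the derivatives of $F_{ij}$ of order at most two with respect to $p$ and to the $Y$-component of $x$. No regularity is required in the other components of $x$.

\begin{lem}\label{taylor}
Assume that $\delta F(\hat\chi)[X]=0$ for all $X\in C^1_c(\R^n;Y)$. Let $K$ be a compact set outside of which either $F=0$ or $\chi=\hat\chi$. Then
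\[
\big|F[\chi]-F[\hat\chi]\big|\le C\|F\|\,\hat\sX(K_+),
\]
where the norm and the integrals are taken over a neighborhood $K_+$.
\end{lem}

\begin{proof}
In the second case, $w$ vanishes outside $K_+$ by Theorem \ref{lip}(i) and (iii). In both cases, part (iv) allows us to replace $\chi$ with $\chi^w$. By the area formula,
\[
F[\chi^w]=\int_{\hat I}F\big(x+\check w,\operatorname{cof}(\mathrm{Id}+\nabla\check w)\hat\nu\big),
\]
and the second argument depends only on $\nabla'\check w$. We expand to first order in $(\check w,\nabla'\check w)$. The linear term is $\delta F(\hat\chi)[\check w]$, which vanishes by cutoff and mollification. The remainder is bounded by \eqref{H1}.
\end{proof}

\begin{lem}\label{glue}
For every partition $\chi$ and every compact set $K$, there is a partition $\tilde\chi$ that equals $\chi$ near $K$, equals $\hat\chi$ outside $K_+$, and satisfies
\[
\hat\sX[\tilde\chi](\R^n\setminus K)\le C\hat\sX[\chi]\big((\partial K)_+\big).
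\]
\end{lem}

\begin{proof}
Let $O$ be the union of the cubes of a unit lattice that have distance at most $1$ from $K$. Choose the lattice so that $\cH(\partial O\cap(I\cup I^w))=0$. Let $\eta$ be a cutoff with $\eta=1$ near $O$, $\supp\eta\subset K_+$, and $|\nabla\eta|\le1$. Set $\tilde\chi=\chi$ in $O$ and $\tilde\chi=\chi^{\eta w}$ elsewhere. We estimate the three new contributions by Theorem \ref{lip}(iii).

By Theorem \ref{lip}(ii), the interfaces created on $\partial O$ lie in $\cS$, and $\cH\mres\partial O$ is regular up to a constant.

On $I_{ij}^{\eta w}$ we have $\hat\nu_{ij}\cdot(x+\eta w)=0$. Hence the tilt there is at most $C|\nabla'(\eta w)|\le C\omega$.

Finally, suppose that $\chi^{\eta w}(x)=\be_i\ne\hat\chi(x)$, and let $y$ be a point of $\hat I$ nearest to $x$. Then $y$ is the orthogonal projection of $x$ onto a facet, and $|x-y|\le|\eta w|(x)\le2|\eta w|(y)$. Also $\hat\tha_i(x)\le C|\eta w|(y)$. So the bulk term is bounded by the integral of $C\omega^2$ over $\hat I\cap(\partial K)_+$.
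\end{proof}

\subsection{Proof of Proposition \ref{criteria}}\label{s:criteria}

(i) By the divergence theorem, $\int_{I\cap U}(\mathbf c_i-\mathbf c_j)\cdot\nu$ has the same value for $\chi$ and $\hat\chi$. So the difference of the energies is $\int_{I\cap U}(\sigma(\nu)-(\mathbf c_i-\mathbf c_j)\cdot\nu)$, and \eqref{dziuk} applies.

(ii) In the plane $|J|\le3$, and \eqref{herring} says that the sum vanishes. So the vectors $\mathbf c_i$, $i\in J$, required in (i) exist. If there is only one norm, put the other $\mathbf c_k$ at their barycenter, whose dual distance from each of them is at most $\frac23$. If $P=3$, only the case $J=\{i,j\}$ needs an argument. Let $\mathscr W_{ij}$ be the convex body with support function $\sigma_{ij}$. The strict triangle inequality gives $D\sigma_{ij}(\hat\nu_{ij})\in\mathscr W_{ij}\subset\operatorname{int}\mathscr W_{ik}+\operatorname{int}\mathscr W_{kj}$, which provides $\mathbf c_k$.

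(iii) If the $a_i$ form a regular simplex with unit edges, then the cone is strictly minimizing for the Euclidean norm. To see this, use (i) with $\mathbf c_i=-a_i$ for $i\in J$ and the other vectors at their barycenter.

Now let the $\sigma_{ij}$ be close to the Euclidean norm. By \eqref{herring}, $|\hat\nu_{ij}+\hat\nu_{jk}+\hat\nu_{ki}|\le C\delta_0$, so all triangles $a_ia_ja_k$ are almost equilateral. After a linear change of variables close to the identity, the cone is regular and $F_{ij}=\sigma_{ij}-|\cdot|$ satisfies $\|F\|\le C\delta_0$. Moreover $F$ is critical, since both terms are. Apply Lemma \ref{taylor} to a compact perturbation shrunk by a factor $s$. The energies and $\hat\sT$ scale like $s^{d-1}$, whereas $\hat\sB=O(s^d)$. Letting $s\to0$ gives
\[
|F[\chi]-F[\hat\chi]|\le C\delta_0\int_I\hat\tau^2,
\]
which can be absorbed if $\delta_0$ is small. \qed

\section{Weak-strong uniqueness for multiphase anisotropic mean curvature flow}\label{s:wsu}

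From now on $\bar\chi$ is a strong solution on $[0,T]$ all of whose tangent cones are strictly minimizing. We use the velocity field and the weights
\[
B=\partial_t\Phi_t\circ\Phi_t^{-1},\qquad\tha_i=\max_jf_j-f_i .
\]
The Lipschitz functions $\tha_i$ are transported by $B$, and the closure of $\bar I_{ij}$ is $\{\tha_i=\tha_j=0\}$. Near this set let $\bar\nu_{ij}=\nabla(f_j-f_i)/|\nabla(f_j-f_i)|$. Choose smooth cutoffs $\phi_{ij}=\phi_{ji}$ with small supports that equal $1$ near this set and are transported by $B$. Put
\[
\xi_{ij}=\phi_{ij}\bar\nu_{ij},\qquad s_{ij}=\phi_{ij}\frac{f_j-f_i}{|\nabla(f_j-f_i)|},\qquad H_{ij}=\phi_{ij}\dvg D\sigma_{ij}(\bar\nu_{ij}).
\]
On $\bar I_{ij}$, the last function is the curvature in \eqref{flow}. For a partition $\chi$ of $\Omega$ let $\tau=|\nu-\xi_{ij}|$ on $I_{ij}$. The \emph{tilt excess} and the \emph{bulk error} at time $t$ are
\[
\sT=\int_I\tau^2,\qquad\sB=\sum_i\int_{A_i}\tha_i\,dx .
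\]
Since $|\{0<\tha_i<s\}|\le Cs$, we have $\|\chi-\bar\chi(t)\|_{L^1}^2\le C\sB$.

\begin{thm}\label{wsu}
Every distributional solution $\chi$ satisfies
\[
(\sT+\sB)(t)\le C\,(\sT+\sB)(0)\qquad\text{for all }t\in[0,T].
\]
In particular, if $\chi(0)=\bar\chi(0)$, then $\chi(t)=\bar\chi(t)$ for all $t\in[0,T]$.
\end{thm}

We will derive this from a stability criterion for random partitions, which also covers the Allen--Cahn system.

\subsection{Charts and localization}

\emph{Charts.} Fix $(x_0,t_0)$, and let $J=J(x_0,t_0)$ and $a_i=\nabla f_i(x_0,t_0)$. By affine independence there is a local diffeomorphism $\Lambda$ with $\Lambda(x_0)=0$, $\nabla\Lambda(x_0)=\mathrm{Id}$, and $(f_j-f_i)(\cdot,t_0)=(a_j-a_i)\cdot\Lambda$ for $i,j\in J$. If its domain is small, then $r^{-1}\Lambda\circ\Phi_{t_0}\circ\Phi_t^{-1}$ maps $\bar\chi(t)$ onto the tangent cone for every $t$ and every $r\in(0,1]$. We call this map a \emph{chart at scale $r$}.

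In a chart, surface integrals are multiplied by $r^{1-d}$, and partitions are extended by the cone outside a ball. We only use sets $K$ in a fixed compact part of the domain of $\Lambda$. For small $r$, the neighborhood $K_+$ then stays inside the chart, so the extension plays no role.

On the domain of a chart we may assume that $\phi_{ij}=1$ for $i,j\in J$ and that $\tha_k\ge c$ for $k\notin J$. Hence, uniformly in $r$,
\begin{equation}\label{compare}
\tau\le C\hat\tau\le C(\tau+\tha_i+\tha_j),\qquad r^{d-1}\hat\sB\le Cr^{-2}\sB,\qquad r^{d-1}\hat\sX\le C\sX_r,
\end{equation}
where $\sX_r$ is the measure $\sum_{i<j}(\tau+\tha_i+\tha_j)^2\,\cH^{d-1}\mres I_{ij}+r^{-2}\sum_i\chi_{A_i}\tha_i\,dx$.

The charts also show that the distance from $\bar I_{ij}$, truncated at $1$, is at most $C(\tha_i+\tha_j)$. Together with \eqref{flow} and the Lipschitz continuity of $\mu_{ij}$, this gives for all unit vectors $p$
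\begin{equation}\label{law}
\Big|H_{ij}+\frac{B\cdot p}{\mu_{ij}(p)}\Big|\le C\big(|p-\xi_{ij}|+\tha_i+\tha_j\big).
\end{equation}

\begin{lem}\label{height}
For every partition and every $r\in(0,1]$,
\[
\int_I(\tha_i+\tha_j)^2\le C(\sT+\sB),\qquad\int_I\min\{r,\tha_i+\tha_j\}\le Cr\sT+C\|\chi-\bar\chi(t)\|_{L^1}.
\]
In particular, $\sX_r(\Omega)\le C(\sT+r^{-2}\sB)$.
\end{lem}

\begin{proof}
Join the vectors $\bo_i$ of the tangent cones by a partition of unity. We obtain smooth fields $\bo_i$ with $\bo_i\cdot\bar\nu_{ij}\ge c$ on $\supp\phi_{ij}$, provided these supports were chosen small enough. Then $1\le C\,\bo_i\cdot\nu+C'\tau^2$ on $\partial^*A_i$ for suitable constants $C,C'$. Multiply by $\tha_i^2$, respectively by $\min\{r,\tha_i\}$, and apply the divergence theorem on $A_i$.
\end{proof}

\emph{Localization.} Multiplication by a cutoff destroys criticality, but this is easily repaired. Let
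\[
\ell_{ij}(x,p)=r\tanh(s_{ij}/r)\,\bar\nu_{ij}\cdot p .
\]
By \eqref{firstvar}, $\delta(\psi\ell)(\bar\chi)[X]=\int_{\bar I}\psi\,X\cdot\bar\nu$ for any smooth coefficients $\psi_{ij}$. The same formula \eqref{firstvar} gives
\[
\delta(\eta F)(\bar\chi)[X]=\delta F(\bar\chi)[\eta X]+\int_{\bar I}(\nabla\eta\cdot DF)\,X\cdot\bar\nu .
\]
So if $F$ is critical at $\bar\chi$, then so is
\begin{equation}\label{loc}
F^\eta_{ij}=\eta F_{ij}-\big(\nabla\eta\cdot DF_{ij}(x,\bar\nu_{ij})\big)\,\ell_{ij}.
\end{equation}
The map $\eta\mapsto F^\eta$ is linear. We have $F^\eta=F$ on open sets where $\eta=1$, and $F^\eta=0$ outside $\supp\eta$. In a chart at scale $r$, the integrand $\ell$ has norm at most $Cr$. Hence, for the integrands used below, the norm of $F^\eta$ stays bounded as $r\to0$ provided $|\nabla^k\eta|\le Cr^{-k}$ for $k\le3$.

\subsection{A G{\aa}rding inequality}

We define the relative energy by
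\[
\mathscr E[\chi]=E[\chi]-E[\bar\chi(t)]-L[\chi],\qquad L[\chi]=\int_IH\,\ell(x,\nu).
\]
It equals $F[\chi]-F[\bar\chi(t)]$ for the integrand $F=\sigma-H\ell$, which is critical at $\bar\chi(t)$ by \eqref{strongvar}.

\begin{lem}\label{garding}
There are $r_0,c,C>0$ such that for all $r\le r_0$, all $t\in[0,T]$, and all partitions $\chi$,
\[
c\,\sT-Cr^{-2}\sB\le\mathscr E[\chi]\le C(\sT+r^{-2}\sB).
\]
\end{lem}

\begin{proof}
For the upper bound, write $F=\sum_\alpha F^{\eta_\alpha}$ with a partition of unity subordinate to finitely many charts. Then apply Lemma \ref{taylor}, \eqref{compare}, and Lemma \ref{height}. We turn to the lower bound.

\emph{Step 1: Local perturbations.} Fix $(x_0,t_0)$ and its chart. Let $r\le R$ and $|t-t_0|\le R$. Within $B_{4R}(x_0)$, the transformed integrand satisfies $\|F-\sigma\|\le CR$. Both $F$ and $\sigma$ are critical at the cone. By Definition \ref{strict} and Lemma \ref{taylor}, every perturbation $\tilde\chi$ of the cone supported in the image of $B_{3R}(x_0)$ satisfies, for small $r$,
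\begin{equation}\label{g1}
F[\tilde\chi]-F[\hat\chi]\ge c\,\hat\sT[\tilde\chi]-CR\,\hat\sX[\tilde\chi]\ge\tfrac c2\hat\sT[\tilde\chi]-C\hat\sB[\tilde\chi].
\end{equation}
The second inequality holds if $R=R(x_0,t_0)$ is small enough.

\emph{Step 2: Cutoffs.} Let $\eta$ be a cutoff supported in $B_{2R}(x_0)$ with $|\nabla^k\eta|\le Cr^{-k}$. We continue to work in the chart. Let $\tilde\chi$ be given by Lemma \ref{glue} for $K=\supp\eta$, and note that $\partial K\subset\supp\nabla\eta$. Choose a cutoff $\eta^*$ with bounded derivatives, supported in $K_+$, that equals $1$ near $K$ and near the closure of $\{\tilde\chi\ne\hat\chi\}$. Then
\[
F^\eta[\chi]-F^\eta[\hat\chi]=\big(F[\tilde\chi]-F[\hat\chi]\big)-\big(F^{\eta^*-\eta}[\tilde\chi]-F^{\eta^*-\eta}[\hat\chi]\big).
\]
The function $\eta^*-\eta$ is supported in $(\supp\nabla\eta)_+$. We estimate the first bracket by \eqref{g1}, the second by Lemma \ref{taylor}, and the excess of $\tilde\chi$ by Lemma \ref{glue}. In the original variables the result reads
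\begin{equation}\label{g2}
F^\eta[\chi]-F^\eta[\bar\chi(t)]\ge c\int_{I\cap\supp\eta}\tau^2-Cr^{-2}\sB-C\sX_r(S),
\end{equation}
where $S$ is any set that contains the $Cr$-neighborhood of $\supp\nabla\eta$.

\emph{Step 3: Summation.} For given $t_0$, cover $\Omega$ by finitely many balls $B_{R_\alpha}(x_\alpha)$ as in Step 1. By averaging, there are radii $R_\alpha'\in(R_\alpha,\frac32R_\alpha)$ such that the $\sqrt r$-neighborhood $S$ of $\bigcup_\alpha\partial B_{R_\alpha'}(x_\alpha)$ satisfies $\sX_r(S)\le C\sqrt r\,\sX_r(\Omega)$.

Let $\psi_\alpha$ be a cutoff that equals $1$ on $B_{R'_\alpha}(x_\alpha)$ and is supported in $B_{R'_\alpha+r}(x_\alpha)$. The functions $\eta_\alpha=\psi_\alpha\prod_{\alpha'<\alpha}(1-\psi_{\alpha'})$ form a partition of unity. Summing \eqref{g2}, we get for $t$ near $t_0$
\[
\mathscr E[\chi]\ge c\,\sT-Cr^{-2}\sB-C\sqrt r\,(\sT+r^{-2}\sB).
\]
Take $r$ small and use the compactness of $[0,T]$.
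\end{proof}

\subsection{A stability criterion}

Fix $T'\in[0,T]$. We \emph{freeze} all objects outside $[0,T']$. That is, we extend $\Phi$, $f$, $H$, and the evolving partitions to $t\in\R$ so that they are constant for $t\le0$ and for $t\ge T'$, and we set $B=0$ at these times. We choose the parameters
\[
\theta=r^6,\qquad\zeta(t)=\mathrm e^{-|t|/\theta}.
\]
For a partition of space-time put $\upsilon=-(N_t+B\cdot N_x)$. If there is a normal velocity, then $\upsilon=(V-B\cdot\nu)|N_x|$. For $\kappa\ge1$ define
\begin{align*}
\sK_\kappa[\chi]&=\int_{\mathbf I}\zeta\min\Big\{\frac{\upsilon^2}{\kappa^2|N_x|},\frac{|\upsilon|}\kappa\Big\},\\
\mathscr P[\chi]&=\int_\R\zeta\,\delta E(\chi(t))[B]\,dt+\int_{\mathbf I}\zeta H\upsilon .
\end{align*}
The following lemma replaces the evolution equations of a calibration.

\begin{lem}\label{spacetime}
Let $r$ be small and $\kappa=r/\theta$. Every frozen partition of space-time satisfies
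\[
\Big|\mathscr P[\chi]-\mathscr P[\bar\chi]+\int_\R\zeta'L[\chi(t)]\,dt\Big|\le C\kappa\Big(\int_\R\zeta\,(\sT+r^{-2}\sB)\,dt+\sK_\kappa[\chi]\Big),
\]
where $C$ does not depend on $r$ or $T'$.
\end{lem}

\begin{proof}
Write $\zeta=\sum_k\zeta_k$, where $\zeta_k$ is supported in $[(k-1)\theta,(k+1)\theta]$ and $|\zeta_k|+\theta|\zeta_k'|\le C\zeta$. Let $G_k$ be the functional $\mathscr P+\int\zeta'L\,dt$ with $\zeta$ replaced by $\zeta_k$. It is the surface integral of an integrand in space-time. We pull it back by $\Phi_t$. Then $\bar\chi$ becomes independent of time, and $E$ becomes a functional $E_t$ whose time derivative is the pullback of $\delta E[B]$.

We claim that $G_k$ is critical at $\bar\chi$ for spatial vector fields $X(x,t)$. By \eqref{strongvar}, the first variation of $E_t$ at $\bar\chi$ is the linear form
\[
l_t(X)=\int_{\bar I(0)}(H\circ\Phi_t)\det\nabla\Phi_t\;X\cdot\bar\nu,
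\]
which is Lipschitz in $t$. By \eqref{firstvar}, the three terms of $G_k$ have the first variations
\[
\int\zeta_k(\partial_tl_t)(X)\,dt,\qquad\int\zeta_k\,l_t(\partial_tX)\,dt,\qquad\int\zeta_k'\,l_t(X)\,dt .
\]
Their sum is $\int\frac d{dt}\big(\zeta_kl_t(X)\big)dt=0$, as claimed.

Localize $G_k$ by \eqref{loc}, using a fixed partition of unity in space and the form $\ell$ of time $0$. Pass to a chart at scale $r$, and divide time by $\theta$. The strong solution becomes a simplicial cone in $\R^{d+1}$ with $Y\subset\R^d\times\{0\}$, so the integrand need not be continuous in time. After the factor $r^{d-1}\theta$ is taken out, the three terms have norms at most $C|\zeta_k|$, $C\kappa|\zeta_k|$, and $Cr|\zeta_k'|$. The total is at most $C\kappa\max\zeta_k$, and the localization changes only the constant.

Under the change of variables, the vector measure $N\,d\cH^d$ becomes
\[
r^{1-d}\theta^{-1}(AN_x,-\upsilon/\kappa)\,d\cH^d
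\]
times a positive factor. This factor and the matrix $A$ are bounded together with their inverses. We distinguish the cases $|\upsilon|\le\kappa|N_x|$ and $|\upsilon|>\kappa|N_x|$ and use \eqref{compare}. It follows that $r^{d-1}\theta\hat\sX$ is bounded by a constant times
\[
\sX_r\,dt+\min\Big\{\frac{\upsilon^2}{\kappa^2|N_x|},\frac{|\upsilon|}\kappa\Big\}\cH^d\mres\mathbf I .
\]
Now apply Lemma \ref{taylor} and sum over the charts and over $k$. The neighborhoods $K_+$ extend over times of length $C\theta$, on which $\zeta$ varies by a bounded factor. Lemma \ref{height} and $L[\bar\chi]=0$ complete the proof.
\end{proof}

\begin{prp}\label{stab}
For every $C_0\ge1$ there are $r>0$ and $C$ with the following property. Let $\chi$ be a frozen random partition of space-time with locally finite expected perimeter. Let $e$ be a frozen bounded function with $m(t):=e(t)-\EE E[\chi(t)]\ge0$, and let $\sD\ge0$ be integrable. Put
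\[
\sY=\EE(\sT+\sB)+m .
\]
Assume that, for some $\mathscr R\ge0$,
\begin{gather}
\EE\sK_\kappa[\chi]\le C_0\int_\R\zeta\,(\kappa^{-2}\sD+m)\,dt\qquad\text{for all }\kappa\ge1,\label{S1}\\
\int_\R\big(-\zeta'e+C_0^{-1}\zeta\sD\big)dt\le\EE\mathscr P[\chi]+C_0\int_\R\zeta\sY\,dt+\mathscr R .\label{S2}
\end{gather}
Then $\sY(T')\le C(\sY(0)+\mathscr R)$.
\end{prp}

\begin{proof}
Until the last step, the constants do not depend on $r$. Let $\sY_r=\EE(\sT+r^{-2}\sB)+m$. By Lemma \ref{garding} there is $C_1$ such that
\[
\mathscr F:=m+\EE\big(\mathscr E+C_1r^{-2}\sB\big)\qquad\text{satisfies}\qquad c\,\sY_r\le\mathscr F\le C\sY_r .
\]
The strong solution satisfies $-\int\zeta'E[\bar\chi]\,dt=\mathscr P[\bar\chi]$. Subtract this from \eqref{S2}, and apply Lemma \ref{spacetime} and \eqref{S1} with $\kappa=r^{-5}$. We obtain
\begin{equation}\label{s1}
\int\big(-\zeta'(m+\EE\mathscr E)+C_0^{-1}\zeta\sD\big)dt\le\int\zeta\big(Cr^{-5}\sY_r+Cr^5\sD\big)dt+\mathscr R .
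\end{equation}

Since $\tha_i$ is transported by $B$, the bulk error satisfies
\[
-\int\zeta'\sB\,dt=\sum_i\int\zeta\int_{A_i}\tha_i\dvg B\,dx\,dt+\int_{\mathbf I}\zeta(\tha_i-\tha_j)\upsilon .
\]
For any $\kappa\ge1$, Young's inequality and Lemma \ref{height} bound the last term by $C\kappa(\int\zeta(\sT+\sB)dt+\sK_\kappa)$. This time we take $\kappa=r^{-3}$. Then \eqref{S1} gives
\begin{equation}\label{s2}
-r^{-2}\int\zeta'\,\EE\sB\,dt\le\int\zeta\big(Cr^{-5}\sY_r+Cr\sD\big)dt .
\end{equation}

Add $C_1$ times \eqref{s2} to \eqref{s1}. For small $r$ the terms containing $\sD$ are absorbed. Because all functions are constant for $t\le0$, we arrive at
\[
r^{-6}\int_0^\infty\zeta\mathscr F\,dt-\mathscr F(0)\le Cr^{-5}\int_0^\infty\zeta\sY_r\,dt+Cr\sY_r(0)+\mathscr R .
\]
Fix $r$ so small that the integral on the right can be absorbed as well. Since $\sY_r$ is constant for $t\ge T'$, we conclude that $\mathrm e^{-T'/\theta}\sY_r(T')\le C(\sY_r(0)+\mathscr R)$.
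\end{proof}

\subsection{Proof of Theorem \ref{wsu}}

We apply Proposition \ref{stab} to the deterministic partition $\chi$, with
\[
e(t)=E[\chi(0)]-\int_0^t\int_{I}\frac{V^2}{\mu(\nu)}\,dt',\qquad\sD=\int_I(V-B\cdot\nu)^2 .
\]
Then $m\ge0$ by the energy dissipation inequality, $m(0)=0$, and \eqref{S1} is immediate. Testing the motion law with $B$ times functions of time gives, for almost every $t\in(0,T')$,
\[
e'+\int_I\frac{(V-B\cdot\nu)^2}{\mu(\nu)}=\delta E(\chi)[B]-\int_I\frac{B\cdot\nu}{\mu(\nu)}(V-B\cdot\nu).
\]
By \eqref{law} and Lemma \ref{height}, the last term is at most $\int_IH\,(V-B\cdot\nu)+C\sD^{1/2}(\sT+\sB)^{1/2}$. Young's inequality yields \eqref{S2} with $\mathscr R=0$ and with $C_0$ independent of $r$. \qed

\section{Convergence of the anisotropic Allen--Cahn system}\label{s:sil}

We keep the assumptions on $\bar\chi$ from Section \ref{s:wsu}. The aim of this section is the following result.

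\begin{thm}\label{sil}
Let $\eps$ be small, and let $u$ be a dissipative solution with
\[
\delta_\eps:=\|u(0)-\bar\chi(0)\|_{L^1}+\big(E_\eps[u(0)]-E[\bar\chi(0)]\big)_+\le1 .
\]
Then
\[
\sup_{t\in[0,T]}\Big(\|u(t)-\bar\chi(t)\|_{L^1}+\big|E_\eps[u(t)]-E[\bar\chi(t)]\big|\Big)\le C\big(\delta_\eps^{1/2}+\eps^{1/4}\big).
\]
There are initial data with $\delta_\eps\le C\eps$.
\end{thm}

We will apply Proposition \ref{stab} to the random partition $\chi^Z$ and to the function $e$ of Definition \ref{diss}. Note that $e\le C$. By \eqref{MM} and Lemma \ref{coarea}(iii),
\begin{equation}\label{round}
m=e-E_\eps[u]+\int_\Omega\mathfrak d\,dx,\qquad\EE\|\chi^Z-u\|_{L^1}\le C\eps .
\end{equation}
Comparing \eqref{innervar} with Lemma \ref{coarea}(i), we find for every vector field $X$
\begin{equation}\label{stress}
\delta E_\eps(u)[X]=\EE\,\delta E(\chi^Z)[X]+\int_\Omega\mathfrak d\dvg X\,dx-\sum_{i<j}\int_\Omega\lambda_{ij}\,q_{ij}\cdot\nabla X\,D\sigma_{ij}(q_{ij})\,dx .
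\end{equation}
The difficulty is the last term, which is of order $m^{1/2}$ rather than $m$. For two phases it can be handled by choosing $B$ with $\bar\nu\cdot\nabla B\,D\sigma(\bar\nu)=0$ on the interface. At an anisotropic junction there is not enough freedom for this. We therefore correct $B$ by a small vector field that depends on $u$.

\subsection{Flatness at a mesoscopic scale}

Let $h>0$ be a small length. If $\phi_{ij}(x)>0$, let $\chi^{ij,x}$ be the partition that equals $\be_i$ on $\{y:(y-x)\cdot\bar\nu_{ij}(x)<0\}$ and $\be_j$ on the opposite half-space. Put
\[
\gamma_{ij}(x)=h^{-d}\|u-\chi^{ij,x}\|_{L^1(B_h(x))}.
\]
If $\phi_{ij}(x)=0$, put $\gamma_{ij}(x)=1$.

\begin{lem}\label{flatness}
For every partition $\chi$ of $\Omega$ and every measurable $u:\Omega\to\GG$,
\[
\int_I\gamma_{ij}^2\le C\big(\sT+\sB+h+h^{-1}\|u-\chi\|_{L^1}\big).
\]
\end{lem}

\begin{proof}
We work in finitely many charts at a fixed scale and apply Theorem \ref{lip}. Since $\gamma_{ij}$ is bounded, part (iv) allows us to integrate over $I^w_{ij}$ instead of $I_{ij}$. We may also discard the points $x$ for which $y_0=x+w(x)$ lies within distance $Ch$ of a junction of the cone, since they have measure at most $Ch$.

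Near a remaining point, $\chi^w$ consists of the phases $i$ and $j$, separated by a Lipschitz graph. The height of this graph over the hyperplane through $x$ with normal $\hat\nu_{ij}$ is $\hat\nu_{ij}\cdot(\check w(y)-\check w(y_0))$, for $y\in\hat I_{ij}$. In the original variables this hyperplane is a level set of $f_j-f_i$. Hence
\[
\gamma_{ij}(x)\le\frac C{h^d}\int_{B_{Ch}(x)}\big(|u-\chi|+1_\cS\big)dy+\frac C{h^d}\int_{\hat I_{ij}\cap B_{Ch}(y_0)}|\check w(y)-\check w(y_0)|\,d\cH^{d-1}(y)+Ch,
\]
where the last term accounts for the curvature of the level set.

The first term is bounded, so it suffices to integrate its first power over $I^w$. The convolution of $\cH^{d-1}\mres I^w$ with $h^{-d}1_{B_{Ch}}$ is regular up to a constant and has density at most $C/h$. By Theorem \ref{lip}(iii), this term contributes at most $Ch^{-1}\|u-\chi\|_{L^1}+C\hat\sX$. The second term is an average of difference quotients. Its squared $L^2$-norm is at most $C\int_{\hat I}|\nabla'\check w|^2$, which is controlled by \eqref{H1}. Finally, use \eqref{compare} and Lemma \ref{height}.
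\end{proof}

\subsection{The curvature term}

\begin{lem}\label{curv}
There is $X\in C([0,T];C^1(\Omega)^d)$ with $|X|\le Ch$ and $|\nabla X|\le C$ such that, for all $t\in[0,T]$,
\[
\delta E_\eps(u)[B-X]\le\EE\,\delta E(\chi^Z)[B]+C\big(\sY+h+\eps/h\big).
\]
\end{lem}

\begin{proof}
Let $k$ be a radial mollifier supported in the unit ball, let $k_h=h^{-d}k(\cdot/h)$, and let $c_k>0$ be the integral of $k$ over a hyperplane through the origin. For $i<j$ choose $\Gamma_{ij}\in C^\infty(\R^P)$ with $\Gamma_{ij}(v)=(v_j-v_i)/(2c_k)$ near $\frac12(\be_i+\be_j)$, and with $\Gamma_{ij}=0$ near the midpoints of all other edges of $\GG$. Define
\[
X=h\sum_{i<j}\Gamma_{ij}(k_h*u)\,z_{ij},\qquad z_{ij}=\phi_{ij}\frac{\bar\nu_{ij}\cdot\nabla B\,D\sigma_{ij}(\bar\nu_{ij})}{\sigma_{ij}(\bar\nu_{ij})^2}\,D\sigma_{ij}(\bar\nu_{ij}).
\]
The bounds on $X$ are clear. We claim that, for all $i<j$ and all unit vectors $p$,
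\begin{equation}\label{pointwise}
|T_{ij}(p):\nabla X|+\big|p\cdot(\nabla B-\nabla X)D\sigma_{ij}(p)\big|^2\le C\big(|p-\xi_{ij}|^2+\gamma_{ij}^2+h\big).
\end{equation}
We may assume that $\gamma_{ij}(x)$ is small, and we drop the indices. Comparing $u$ with $\chi^{ij,x}$ shows that only one summand of $X$ is active near $x$, and that
\[
\nabla X(x)=z\otimes a+O(h)\qquad\text{with }|a-\bar\nu|\le C\gamma .
\]
The second estimate in \eqref{pointwise} now follows from $\bar\nu\cdot(z\otimes\bar\nu)D\sigma(\bar\nu)=\phi\,\bar\nu\cdot\nabla B\,D\sigma(\bar\nu)$, together with $1-\phi\le|p-\xi|$ and $|p-\bar\nu|\le2|p-\xi|$.

For the first estimate, recall that $z$ is a bounded multiple of $D\sigma(\bar\nu)$. We have
\[
T(p):\big(D\sigma(\bar\nu)\otimes a\big)=\sigma(p)\,D\sigma(\bar\nu)\cdot a-\big(D\sigma(\bar\nu)\cdot p\big)\big(D\sigma(p)\cdot a\big).
\]
By \eqref{dziuk}, both products equal $\sigma(p)\sigma(a)$ up to $C(|p-\bar\nu|^2+\gamma^2)$. This proves \eqref{pointwise}.

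Now apply \eqref{stress} to $B-X$. The term containing $\mathfrak d$ is at most $Cm$. The term $\EE\,\delta E(\chi^Z)[X]$ is controlled by the first part of \eqref{pointwise}. For the term containing $\lambda_{ij}$, note that Young's inequality and \eqref{equi} give
\[
|\lambda_{ij}||q_{ij}|\,b\le C\mathfrak d+C\rho_{ij}|q_{ij}|\,b^2
\]
for bounded $b\ge0$. We use this together with the second part of \eqref{pointwise}. By Lemma \ref{coarea}(i), the total error is at most
\[
Cm+C\,\EE\int_{I}\big(\tau^2+\gamma_{ij}^2+h\big),
\]
where $I$ denotes the interfaces of $\chi^Z$. Lemma \ref{flatness} and \eqref{round} finish the proof.
\end{proof}

\subsection{The velocity term}

Put
\[
\dot u=\partial_tu+B\cdot\nabla u,\qquad\dot q_{ij}=u_i\dot u_j-u_j\dot u_i,\qquad\sD=\eps\|\dot u\|_{L^2}^2 .
\]
The frozen extension of $u$ belongs to $H^1_{\rm loc}(\Omega\times\R)$. So Lemma \ref{coarea}(i) applies in space-time, where it replaces $(N_x,\upsilon)$ with $\rho_{ij}\,(q_{ij},-\dot q_{ij})$.

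\begin{lem}\label{vel}
Condition \eqref{S1} holds with $C_0$ independent of $r$. Moreover, for almost every $t\in(0,T')$,
\[
\Big|(\dot u,B\cdot\nabla u)_u+\sum_{i<j}\int_\Omega H_{ij}\rho_{ij}\dot q_{ij}\,dx\Big|\le C\sD^{1/2}(\sY+\eps)^{1/2}.
\]
\end{lem}

\begin{proof}
We drop the indices. If $\rho\le2\eps\sigma(q)$, then $\rho\,\dot q^2/(\kappa^2|q|)\le C\eps\dot q^2/\kappa^2$. Otherwise $\rho\le2|\lambda|$, and then $\rho|\dot q|/\kappa\le\eps\dot q^2/\kappa^2+2\mathfrak d$. This proves \eqref{S1}.

The expression in the second claim equals $\sum_{i<j}\int_\Omega\dot q\,\big(\eps g(q)B\cdot q+H\rho\big)dx$. We have $|g(q)-\sigma(q)/\mu(q)|\,|q|\le C$ and $\rho=\eps\sigma(q)-\lambda$. With $p=q/|q|$, estimate \eqref{law} therefore gives
\[
|\eps g(q)B\cdot q+H\rho|\le C\eps+C|\lambda|+C\eps|q|\big(|p-\xi|+\tha_i+\tha_j\big).
\]
By \eqref{equi} and Lemmas \ref{coarea}(i) and \ref{height}, the square of the right-hand side has integral at most $C\eps(\sY+\eps)$. The Cauchy--Schwarz inequality concludes the proof.
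\end{proof}

\subsection{Proof of Theorem \ref{sil}}

\emph{Stability.} Choose $h=\eps^{1/2}$ and use $B-X$ as the test field in \eqref{dissineq}, so that $v=\dot u-X\cdot\nabla u$. Since $\eps\|X\cdot\nabla u\|_{L^2}^2\le Ch^2$ and $\eps\|\nabla u\|_{L^2}^2\le C$, Young's inequality gives
\[
c_*\eps\|v\|_{L^2}^2-(v,(B-X)\cdot\nabla u)_u\ge\tfrac{c_*}2\sD-(\dot u,B\cdot\nabla u)_u-Ch .
\]
The defect term in \eqref{dissineq} is at most $Cm$. Hence Lemmas \ref{curv} and \ref{vel} yield \eqref{S2}, with $C_0$ independent of $r$ and with $\mathscr R=C\eps^{1/2}$. Proposition \ref{stab} gives
\begin{equation}\label{final}
\sY(t)\le C\big(\sY(0)+\eps^{1/2}\big)\qquad\text{for all }t\in[0,T].
\end{equation}

\emph{The initial error.} Since $|s_{ij}|\le C(\tha_i+\tha_j)$, Lemma \ref{height} shows that
\begin{equation}\label{Lbound}
|L[\chi]|\le Cr\sT+C\|\chi-\bar\chi\|_{L^1}.
\end{equation}
We also have $\sB\le C\|\chi-\bar\chi\|_{L^1}$. Use the lower bound in Lemma \ref{garding} with a small fixed $r$, and absorb the first term of \eqref{Lbound}. At $t=0$ we obtain from \eqref{round}
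\[
\sY(0)\le C\big(e(0)-E[\bar\chi(0)]\big)_++C\,\EE\|\chi^Z(0)-\bar\chi(0)\|_{L^1}\le C(\delta_\eps+\eps).
\]

\emph{Conclusion.} By \eqref{round}, we have $\|u-\bar\chi\|_{L^1}\le C\eps+C\sY^{1/2}$. By Lemma \ref{garding} and \eqref{Lbound},
\[
\big|E_\eps[u]-E[\bar\chi]\big|\le m+\EE|\mathscr E|+\EE|L|\le C\big(\sY+\sY^{1/2}\big).
\]
Together with \eqref{final}, this proves the estimate.

\emph{Well-prepared data.} Let $\Theta(z)=\frac12(1+\sin(8z/\pi))$ for $|z|\le\pi^2/16$, extended by $0$ and $1$. It solves $\Theta'=\frac8\pi\sqrt{\Theta(1-\Theta)}$. Choose smooth positive functions $\alpha_{ij}=\alpha_{ji}$ that equal $\sigma_{ij}(\nabla(f_j^0-f_i^0))$ near $\bar I_{ij}(0)$. Set
\[
\tilde u_j=\prod_{i\ne j}\Theta\Big(\frac{f_j^0-f_i^0}{\eps\alpha_{ij}}\Big),\qquad u(0)=\frac{\tilde u}{\sum_j\tilde u_j}.
\]
The denominator is at least $2^{1-P}$, so $|\nabla u(0)|\le C/\eps$. Outside the $C\eps$-neighborhood of the interfaces, $u(0)=\bar\chi(0)$. The $C\eps$-neighborhood of the junctions has volume $O(\eps^2)$ and therefore carries energy $O(\eps)$.

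In the remaining layer around $\bar I_{ij}(0)$ only two phases are present, and $u_j(0)=\Theta((f^0_j-f^0_i)/(\eps\alpha_{ij}))$. There $\eps\sigma_{ij}(q_{ij})=\sqrt W+O(\eps)$. Since $\int_0^1\frac8\pi\sqrt{s(1-s)}\,ds=1$, the coarea formula shows that this layer has energy $\int_{\bar I_{ij}(0)}\sigma_{ij}(\bar\nu_{ij})\,d\cH^{d-1}+O(\eps)$. Hence $\delta_\eps\le C\eps$. \qed

\end{document}
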